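\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\ok}{\overline{k}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\uA}{\underline{A}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\AV}{\mathrm{AV}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
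\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Nilpotent elements and prime ideals]{Nilpotent elements and prime ideals in the Grothendieck ring of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over every field the Grothendieck ring of varieties is neither reduced nor Noetherian, even after tensoring with $\Q$. No resolution of singularities is assumed.
\end{abstract}

\maketitle

\section{Introduction}

For a field $k$, the Grothendieck ring $K_0(\Var_k)$ has one generator $[X]$ for each $k$-variety $X$ up to isomorphism, and one relation $[X]=[Z]+[X-Z]$ for each closed subvariety $Z\subset X$. Its product comes from the product of varieties. We write $\Lb$ for the class of the affine line.

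Most of what is known about this ring concerns characteristic zero. There M.~Larsen and V.~Lunts \cite{LL} deduced from weak factorization that the class of a smooth projective variety determines its stable birational type. B.~Poonen \cite{Poonen} combined this with the Albanese variety to find zero divisors, and L.~Borisov \cite{Borisov} proved that $\Lb$ is one. Elements of finite additive order were recently constructed in \cite{Torsion}. In characteristic zero the ring is also known not to be Noetherian, see Q.~Liu and J.~Sebag \cite{LS}. Over finite fields, N.~Naumann \cite{Naumann} found infinitely many algebraically independent classes and infinitely many zero divisors. His zero divisors are the classes of finite field extensions and have no counterpart over $\overline{\F}_p$. Finer invariants in positive characteristic were obtained by T.~Annala, M.~Satriano and E.~Sundbo \cite{ASS}, on the assumption of a weak form of resolution of singularities.

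This note answers two questions for all fields at once.\\
Is the algebra $K_0(\Var_k)\otimes\Q$ reduced? Is it Noetherian?\\
Both answers are negative. To our knowledge, nilpotent elements of infinite additive order are new even for $k=\mathbb{C}$, and the second question was open for $k=\overline{\F}_p$.

The sections are organized as follows.\\
A nilpotent element is killed by every homomorphism to a reduced ring, so point counts and Hodge numbers cannot detect it. In section \ref{measure} we therefore construct a version of Poonen's Albanese homomorphism in arbitrary characteristic (theorem \ref{albanese}). It is the Euler characteristic of a sheaf on the Berkovich space of a variety.\\
In section \ref{nilpotents} we use the failure of cancellation for abelian varieties with multiplication by a definite quaternion algebra to produce infinitely many linearly independent nilpotent elements over any field (theorem \ref{main}). In characteristic zero the order of nilpotency is unbounded. It follows that the group of units of $K_0(\Var_k)$ has infinite rank (corollary \ref{units}).\\
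In section \ref{primes} we use Frobenius eigenvalues of elliptic curves to construct an infinite ascending chain of prime ideals. This chain survives the inversion of $\Lb$ (theorem \ref{chain}).

A variety is a separated scheme of finite type over a field. Throughout, $p$ denotes the characteristic exponent of the base field, so $p=1$ in characteristic zero.

\begin{defn}
Let $k$ be algebraically closed. A \emph{$p$-isogeny} is an isogeny whose degree is a power of $p$. We denote by $\AV_k$ the set of abelian varieties over $k$ up to $p$-isogeny. It is a monoid under the product, and $\Z[\AV_k]$ is its monoid ring.
\end{defn}

In characteristic zero a $p$-isogeny is an isomorphism.

\section{The Albanese measure}\label{measure}

In this section $k$ is algebraically closed.

\begin{theorem}\label{albanese}
There is a ring homomorphism
\[
\mu:K_0(\Var_k)\longrightarrow\Z[\AV_k]
\]
such that $\mu([X])=[\Alb X]$ for every connected smooth projective variety $X$.
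\end{theorem}

In characteristic zero this is due to Poonen \cite{Poonen}. The proof below works in every characteristic and is completed in subsection \ref{euler}.

\subsection{A sheaf on the Berkovich space}

We give $k$ the trivial absolute value. A point $x$ of the Berkovich space $X^{\an}$ of a variety $X$ consists of a point $\eta\in X$ and a non-archimedean absolute value on $k(\eta)$ which is trivial on $k$. We write $\Hc(x)$ for the completion of $k(\eta)$, $\Hc(x)^\circ$ for its valuation ring, $\widetilde{\Hc}(x)$ for its residue field, and
\[
F_x:=\widetilde{\Hc}(x)^{\pf}
\]
for the perfect closure of the latter. We use the following standard facts.
\begin{itemize}
\item[a)] The space $X^{\an}$ is locally compact and Hausdorff. Open and closed immersions induce open and closed embeddings, and proper morphisms induce proper maps \cite[\S 3.5]{Ber90}.
\item[b)] The local ring $\Oh_x$ of $X^{\an}$ at $x$ is henselian. Its residue field $\kappa(x)$ is a dense subfield of $\Hc(x)$ whose valuation ring is henselian \cite[2.1.5, 2.3.3, 2.4.3]{Ber93}.
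\end{itemize}

Let $A$ be an abelian variety over $k$, and let $\mathrm{Fr}^n:A\to A^{(n)}$ be the $n$-fold relative Frobenius (the identity if $p=1$). For a field $F\supset k$ these maps identify $A(F^{\pf})$ with $\varinjlim_n A^{(n)}(F)$.

Let $U\subset X^{\an}$ be open and let $f:U\to A$ be a morphism of locally ringed spaces over $k$. At each $x\in U$ it gives an element of $A(\Hc(x))=A(\Hc(x)^\circ)$, whose reduction we denote by $\tilde f(x)\in A(\widetilde{\Hc}(x))$. We define a sheaf of sets $\uA_X$ on $X^{\an}$ as follows. A section is a function $x\mapsto s(x)\in A(F_x)$ such that, locally, $\mathrm{Fr}^n\circ s=\tilde f$ for some $n$ and some morphism $f$ to $A^{(n)}$.

\begin{lemma}\label{stalk}
Evaluation at $x$ identifies the stalk of $\uA_X$ at $x$ with $A(F_x)$.
\end{lemma}

\begin{proof}
It suffices to prove two statements, which we then apply to each $A^{(n)}$.

First, every element of $A(\widetilde{\Hc}(x))$ has the form $\tilde f(x)$. Indeed, the germs at $x$ of morphisms to $A$ form the set $A(\Oh_x)$. Since $A$ is smooth and proper, b) shows that both maps in
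\[
A(\Oh_x)\longrightarrow A(\kappa(x))=A(\kappa(x)^\circ)\longrightarrow A(\widetilde{\Hc}(x))
\]
are surjective.

Second, if $\tilde f(x)=\tilde g(x)$ then $\tilde f=\tilde g$ near $x$. Put $h=f-g$. Choose an affine neighbourhood $\Spec R$ of $0\in A$ and generators $t_1,\ldots,t_r$ of the $k$-algebra $R$ which vanish at $0$. Then $\tilde h(y)=0$ if and only if $h(y)\in\Spec R$ and $|h^*t_i(y)|<1$ for all $i$. This is an open condition on $y$.
\end{proof}

A morphism $g:X'\to X$ induces a map $g^{-1}\uA_X\to\uA_{X'}$. On stalks it is the inclusion $A(F_{g(x')})\subset A(F_{x'})$.

We now let $A$ vary. Let $\Cc$ be the category whose objects are the abelian varieties over $k$ and whose morphisms are all $k$-morphisms between their perfections:
\[
\Hom_{\Cc}(B,A):=\Mor_k(B^{\pf},A^{\pf})=\varinjlim_n\Mor_k(B,A^{(n)}).
\]
Then $A\mapsto\uA_X$ is a functor on $\Cc$. Up to a translation, an isomorphism in $\Cc$ is given by a homomorphism $B\to A^{(n)}$ which is bijective on $k$-points. Hence objects which are isomorphic in $\Cc$ have the same class in $\AV_k$.

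For an integral variety $X$, let $\Alb X$ be its Albanese variety in the sense of rational maps \cite[II, \S 3]{Lang}. It satisfies $\Mor_k(\Alb X,A)=A(k(X))$, commutes with products, and is the usual Albanese variety if $X$ is smooth and projective. Thus
\begin{equation}\label{represent}
\Hom_{\Cc}(\Alb X,A)=A(k(X)^{\pf}).
\end{equation}

Let $\Mc$ be the abelian category of all functors from $\Cc$ to abelian groups. By Yoneda's lemma the functors
\[
h_B:=\Z[\Hom_{\Cc}(B,-)]
\]
are projective objects of $\Mc$. Let $\Z[\uA_X]$ be the free abelian sheaf on $\uA_X$. The compactly supported sections of its Godement resolution depend functorially on $A$, so they form a complex $C(X)$ in $\Mc$ with
\[
C(X)(A)=R\Gamma_c(X^{\an},\Z[\uA_X]).
\]
For the formalism of $R\Gamma_c$ on locally compact spaces we refer to \cite[\S 2.5--2.6]{KS}.

\begin{lemma}\label{formal}
\begin{itemize}
\item[i)] For $Z\subset X$ closed there is an exact triangle
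\[
C(X-Z)\longrightarrow C(X)\longrightarrow C(Z)\longrightarrow
\]
in the derived category $D(\Mc)$.
\item[ii)] If $X'\to X$ is finite, surjective and radicial, then $C(X')\simeq C(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
By lemma \ref{stalk}, $\uA_X$ restricts to $\uA_Z$ and to $\uA_{X-Z}$. So i) is the localization triangle, which is natural in the sheaf. In ii) the map of Berkovich spaces is a proper bijection, hence a homeomorphism, and it does not change the fields $F_x$.
\end{proof}

\subsection{Quotients of smooth projective varieties}

\begin{prop}\label{quotient}
Let a finite group $G$ act on a connected smooth projective variety $Y$, and put $X=Y/G$. Then $C(X)\simeq h_{\Alb X}$ in $D(\Mc)$.
\end{prop}

The flow used in the proof is that of Berkovich \cite{Ber99}; see also Thuillier \cite{Thuillier} for the case of a trivial absolute value. We have to show that it acts on our sheaves.

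\begin{proof}
Let $\xi_X\in X^{\an}$ be the generic point of $X$ with the trivial absolute value, and put $W_X=X^{\an}-\{\xi_X\}$. Define $\xi_Y$ and $W_Y$ in the same way. By lemma \ref{stalk} and (\ref{represent}), the stalk of $\Z[\uA_X]$ at $\xi_X$ is $h_{\Alb X}(A)$, naturally in $A$. So it suffices to prove, for each fixed $A$, that
\begin{equation}\label{vanish}
H^*_c(W_X,\Z[\uA_X])=0.
\end{equation}

\emph{Step 1: the flow.} Cover $Y$ by finitely many affine open sets $U=\Spec R$ with \'etale coordinates $t_1,\ldots,t_d$. Put
\[
U^\circ:=\{y\in U^{\an}:|f(y)|\le 1\text{ for all }f\in R\}.
\]
These sets are compact, and they cover $Y^{\an}$ by the valuative criterion of properness. The completion of $R\otimes_kR$ along the diagonal is $R[[T_1,\ldots,T_d]]$, where $R$ is the first factor and $T_i=1\otimes t_i-t_i\otimes 1$. We write $\sum_\alpha g_\alpha T^\alpha$ for the image of $g\in R\otimes_k R$, and $D_\alpha f:=(1\otimes f)_\alpha$ for $f\in R$. In particular $D_0f=f$.

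For $y\in U^\circ$ and $0\le r<1$ define a point $\sigma(y,r)\in(Y\times Y)^{\an}$ by the multiplicative seminorm
\[
g\longmapsto\max_\alpha|g_\alpha(y)|\,r^{|\alpha|}\qquad(g\in R\otimes_kR,\ 0^0=1).
\]
It is the pull-back of the Gauss seminorm of radius $r$ on $\Hc(y)^\circ[[T]]$. This ring is the completion of $Y\times\Spec\Hc(y)^\circ$ along the section defined by $y$. A change of coordinates is an $\Hc(y)^\circ$-algebra automorphism preserving the ideal $(T)$. Neither it nor its inverse increases the Gauss seminorm, so $\sigma(y,r)$ does not depend on the chart.

For fixed $g$ the displayed maximum is a locally uniform limit of continuous functions of $(y,r)$. We thus obtain continuous $G$-equivariant maps
\[
\sigma:Y^{\an}\times[0,1)\longrightarrow(Y\times Y)^{\an},\qquad
\phi:=\pr_2\circ\sigma:Y^{\an}\times[0,1)\longrightarrow Y^{\an}.
\]
The composite $\pr_1\circ\sigma$ is the projection $\pr:Y^{\an}\times[0,1)\to Y^{\an}$, and $\sigma(-,0)$ is the diagonal.

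\emph{Step 2: $\phi$ restricts to a proper map $W_Y\times[0,1)\to W_Y$.} For a nonzero ideal sheaf $I\subset\Oh_Y$ put
\[
|I|(y):=\max_{f\in I(U)}|f(y)|\qquad(y\in U^\circ).
\]
This defines a continuous function $Y^{\an}\to[0,1]$. It is less than $1$ exactly when the centre of $y$ lies in the zero set of $I$. The only point centred at the generic point of $Y$ is $\xi_Y$. Hence the open sets $\{|I|<\rho\}$ with $\rho<1$ cover $W_Y$. They form a directed family, as one sees by multiplying ideals. So every compact subset of $W_Y$ lies in a compact set $K=\{|I|\le\rho\}\subset W_Y$.

A nonzero function has a nonzero Taylor series at every closed point. So there is an $m\ge1$ such that, on each chart, the $D_\alpha f$ with $f\in I(U)$ and $|\alpha|\le m$ generate the unit ideal. This gives
\[
\max(|I|(y),r^m)\le|I|(\phi(y,r))\le\max(|I|(y),r).
\]
By the second inequality $\phi$ maps $W_Y\times[0,1)$ to $W_Y$. By the first, $\phi^{-1}(K)$ is contained in the compact set $K\times[0,\rho^{1/m}]$.

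\emph{Step 3: the action on $\uA_Y$.} For $r>0$ the field $\Hc(\sigma(y,r))$ embeds over $\Hc(y)$ into the completion of $\Hc(y)(T_1,\ldots,T_d)$ for the Gauss norm. The residue field of a Gauss norm is purely transcendental over $\widetilde{\Hc}(y)$. Over any field, a rational map from an affine space to an abelian variety is constant. Applying this to all $A^{(n)}$ we find
\[
A(F_y)=A(F_{\sigma(y,r)}),
\]
and this holds trivially for $r=0$. By lemma \ref{stalk}, the map $\pr^{-1}\uA_Y\to\sigma^{-1}\uA_{Y\times Y}$ induced by $\pr_1$ is therefore an isomorphism. Composing its inverse with the map induced by $\pr_2$ gives a $G$-equivariant map of sheaves
\[
\theta:\phi^{-1}\uA_Y\longrightarrow\pr^{-1}\uA_Y,
\]
which is the identity on $Y^{\an}\times\{0\}$.

\emph{Step 4: descent to $X$.} Let $\pi:Y^{\an}\to X^{\an}$ be the projection. Let $y\in Y^{\an}$ have image $x$ and stabilizer $G_y$. The group $G$ acts transitively on $\pi^{-1}(x)$, the extension $\widetilde{\Hc}(y)/\widetilde{\Hc}(x)$ is normal, and $G_y$ surjects onto its automorphism group. This is the theory of decomposition groups, applied first to the points of $Y$ and then to valuations \cite[V, \S 2 and VI, \S 8]{Bourbaki}. Consequently $X^{\an}=Y^{\an}/G$ and $F_x=F_y^{G_y}$. So $\pi^{-1}\uA_X$ is a subsheaf of $\uA_Y$, with stalk $A(F_y)^{G_y}$ at $y$.

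The map $\phi$ descends to $\bar\phi:X^{\an}\times[0,1)\to X^{\an}$. Since $\pi^{-1}(\xi_X)=\{\xi_Y\}$, step 2 shows that $\bar\phi$ restricts to a proper map $W_X\times[0,1)\to W_X$.

We have $G_y\subset G_{\phi(y,r)}$, and the stalk $A(F_{\phi(y,r)})\to A(F_y)$ of $\theta$ is $G_y$-equivariant. It therefore carries $G_{\phi(y,r)}$-invariants to $G_y$-invariants. Hence $\theta$ restricts to a $G$-equivariant map between the inverse images of $\bar\phi^{-1}\uA_X$ and $\pr^{-1}\uA_X$ under $q:=\pi\times\id$. Every sheaf $\mathcal{E}$ on $X^{\an}\times[0,1)$ satisfies $\mathcal{E}=(q_*q^{-1}\mathcal{E})^G$, as one checks on stalks. So we obtain
\[
\bar\theta:\bar\phi^{-1}\uA_X\longrightarrow\pr^{-1}\uA_X,
\]
which is again the identity for $r=0$.

\emph{Step 5: proof of (\ref{vanish}).} Put $\Fc=\Z[\uA_X]$ and $W'=W_X\times[0,1)$. Pull-back along the proper map $\bar\phi$, the map $\bar\theta$, and restriction to $r=0$ give homomorphisms
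\[
H^*_c(W_X,\Fc)\longrightarrow H^*_c(W',\bar\phi^{-1}\Fc)\longrightarrow H^*_c(W',\pr^{-1}\Fc)\longrightarrow H^*_c(W_X,\Fc)
\]
whose composite is the identity. The compactly supported cohomology of $[0,1)$ with constant coefficients is zero. By base change $R\,\pr_!\,\pr^{-1}\Fc=0$, so the third group vanishes.
\end{proof}

\subsection{Euler characteristics}\label{euler}

Let $\Dc\subset D(\Mc)$ be the full subcategory of objects isomorphic to a bounded complex of finite direct sums of functors $h_B$. As the $h_B$ are projective, morphisms in $D(\Mc)$ between such complexes are homotopy classes of chain maps. In particular $\Dc$ is a triangulated subcategory.

\begin{lemma}\label{trace}
There is a function $\chi$ from isomorphism classes of objects of $\Dc$ to $\Z[\AV_k]$ which is additive in exact triangles and satisfies $\chi(h_B)=[B]$.
\end{lemma}

\begin{proof}
We use a trace in the manner of Hattori and Stallings. Let $f$ be an endomorphism of $B$ in $\Cc$. Put $\tau(f)=[B']$ if there are $n\ge1$ and morphisms $i:B'\to B$, $r:B\to B'$ in $\Cc$ with $ri=\id$ and $ir=f^n$. Otherwise put $\tau(f)=0$. This is well defined. Indeed, if $f^n$ and $f^m$ are idempotent then $f^n=f^{nm}=f^m$, and a splitting of an idempotent is unique up to isomorphism.

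For $f:B\to B_1$ and $g:B_1\to B$ we have $\tau(gf)=\tau(fg)$. Indeed, suppose that $ri=\id$ and $ir=(gf)^n$. Then $i'=fi$ and $r'=r(gf)^{n-1}g$ satisfy $r'i'=\id$ and $i'r'=(fg)^{2n}$. The situation is symmetric in $f$ and $g$.

An endomorphism of $\bigoplus_jh_{B_j}$ is a matrix whose entries are integral linear combinations of morphisms of $\Cc$. We define its trace by extending $\tau$ linearly and summing over the diagonal. Then $\tr(ab)=\tr(ba)$. For an endomorphism $a$ of a bounded complex $P$ of such sums put $L(a)=\sum_i(-1)^i\tr(a|P^i)$. It follows that $L(a)$ depends only on the homotopy class of $a$, and that $L(ab)=L(ba)$. So $\chi(P):=L(\id_P)$ is invariant under homotopy equivalence. It is clearly additive on mapping cones, and $\tau(\id_B)=[B]$.
\end{proof}

\begin{proof}[Proof of theorem \ref{albanese}]
We use de Jong's theorem \cite[Theorem 7.3]{deJong} in the following form. For an integral projective variety $X$ there are a connected smooth projective variety $Y$, a finite group $G$ acting on $Y$, and a $G$-invariant alteration $Y\to X$ such that $k(Y)^G$ is purely inseparable over $k(X)$. Hence every integral variety has a dense open subset $U$ which receives a finite surjective radicial morphism from a dense open subset of some $Y/G$.

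By induction on the dimension, lemma \ref{formal} and proposition \ref{quotient} now show that $C(X)\in\Dc$ for every variety $X$. So
\[
\mu([X]):=\chi(C(X))
\]
defines a homomorphism of groups, and $\mu([Y/G])=[\Alb(Y/G)]$.

Let $J\subset K_0(\Var_k)$ be the subgroup generated by the differences $[X']-[X]$ with $X'\to X$ finite, surjective and radicial. It is an ideal, and $\mu(J)=0$ by lemma \ref{formal}, ii). The same induction shows that the classes $[Y/G]$ generate the group $K_0(\Var_k)/J$. Finally,
\[
(Y/G)\times(Y'/G')=(Y\times Y')/(G\times G')
\]
and $\Alb$ commutes with products. Hence $\mu$ is a ring homomorphism.
\end{proof}

\begin{rem}
The measure $\mu$ takes the same value on universally homeomorphic varieties. It therefore does not decide whether such varieties have the same class in $K_0(\Var_k)$. That question of Nicaise and Sebag is answered conditionally in \cite{ASS}.
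\end{rem}

\section{Nilpotent elements}\label{nilpotents}

\begin{theorem}\label{main}
Let $k$ be any field.
\begin{itemize}
\item[i)] There are infinitely many nilpotent elements of $K_0(\Var_k)$ which are linearly independent in $K_0(\Var_k)\otimes\Q$. They can be chosen to come from the prime field. In particular $K_0(\Var_k)\otimes\Q$ is not reduced.
\item[ii)] If $k$ has characteristic zero, then for every $m\ge1$ there is a nilpotent $z\in K_0(\Var_k)$ with $z^m\neq0$ in $K_0(\Var_k)\otimes\Q$.
\end{itemize}
\end{theorem}

\begin{rem}
The simplest example is over $\overline{\F}_{11}$. Let $E$ and $E'$ be the supersingular elliptic curves with $j$-invariants $0$ and $1728$. By a theorem of Deligne \cite[Theorem 3.5]{Shioda}, $E\times E\simeq E\times E'\simeq E'\times E'$, so $([E]-[E'])^2=0$. A $p$-isogeny from $E$ is purely inseparable and $j(E)\in\F_{11}$, so $E$ and $E'$ are not $p$-isogenous. By theorem \ref{albanese}, $[E]-[E']$ has infinite additive order. The construction below is a variant of this classical failure of cancellation over definite quaternion orders, for which see also \cite{Swan}.
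\end{rem}

\subsection{Failure of cancellation}\label{cancellation}

Let $k_0$ be a prime field and $\ok_0$ an algebraic closure. We fix an abelian variety $S$ over $\ok_0$ such that $O:=\End(S)$ is an order in a definite quaternion algebra $D$ over $\Q$.

In positive characteristic we take a supersingular elliptic curve. Then $O$ is a maximal order and $D$ is ramified at $p$ \cite{Deuring}. In characteristic zero every definite $D$ occurs. Indeed, $D$ is the endomorphism algebra of a complex abelian sixfold \cite[Theorem 5]{Shimura}. Moreover, an abelian variety over a finitely generated field of characteristic zero has a specialization over a number field with the same geometric endomorphism algebra \cite[Corollary 1.5]{Noot}.

The group
\[
\Gamma:=O[1/p]^\times/p^{\Z}
\]
is finite. Indeed, $O^\times$ is finite because the reduced norm is positive definite. If $p>1$, an element of $O[1/p]^\times$ of reduced norm $1$ lies in $O^\times$, since $O\otimes\Z_p$ is the valuation ring of a division algebra. So $|\Gamma|\le2|O^\times|$.

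We also fix an elliptic curve $B$ over $\ok_0$ with commutative endomorphism ring. Since $S$ is simple and $O$ is not commutative, there are no nonzero homomorphisms in either direction between a Galois conjugate of $S$ and a Galois conjugate of $B$. Choose a finite extension $k_1/k_0$ and models of $S$ and $B$ over $k_1$ such that all endomorphisms of $S$ are defined over $k_1$.

Let $N\ge5$ be a prime, $N\neq p$, such that
\begin{equation}\label{choiceN}
O/NO\simeq M_2(\F_N)\quad\text{and}\quad N\ge[k_1:k_0]\cdot|\Gamma|.
\end{equation}
All but finitely many primes qualify. The $O/NO$-module $S[N]$ contains a copy $V$ of the standard module $\F_N^2$. Fix a point $b\in B$ of order $N$, and for $0\neq v\in V$ put
\[
A_v:=(S\times B)/\langle(v,b)\rangle.
\]
Let $k_2\supset k_1$ be a finite Galois extension of $k_0$ over which all points of $S[N]$ and $B[N]$ are rational. The $A_v$ are defined over $k_2$.

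\begin{lemma}\label{products}
For all nonzero $v,w,v',w'\in V$ we have $A_v\times A_w\simeq A_{v'}\times A_{w'}$ over $k_2$.
\end{lemma}

\begin{proof}
Choose $u,u'\in\mathrm{SL}_2(\F_N)\subset(O/NO)^\times$ with $uv=v'$ and $u'w=w'$. As $N\ge5$, both are products of commutators. By Whitehead's lemma, $\diag(a,a^{-1})$ is a product of elementary $2\times2$ matrices for every unit $a$ of a ring. The identity
\[
\diag(aca^{-1}c^{-1},1)=\diag(a,a^{-1})\,\diag(c,c^{-1})\,\diag((ca)^{-1},ca)
\]
then shows that $\diag(u,1)$ is a product of elementary matrices over $O/NO$. The same holds for $\diag(1,u')$.

Elementary matrices lift to $\mathrm{GL}_2(O)$. So $\diag(u,u')$ lifts to an automorphism $g$ of $S\times S$, defined over $k_1$, with $g(v,0)=(v',0)$ and $g(0,w)=(0,w')$. The automorphism $g\times\id$ of $S^2\times B^2$ induces the required isomorphism.
\end{proof}

\begin{lemma}\label{distinct}
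Given $0\neq v\in V$, there is $0\neq w\in V$ such that $A_w$ is not $p$-isogenous over $\ok_0$ to any conjugate $\sigma A_v$, $\sigma\in\Gal(\ok_0/k_0)$.
\end{lemma}

\begin{proof}
The natural maps embed $S$ and $B$ into $A_w$, and their intersection is the subgroup $\langle w\rangle$ of $S$. Suppose that $f:\sigma A_v\to A_w$ is a $p$-isogeny. The quotients $A_w/S$ and $A_w/B$ are isogenous to $B$ and $S$ respectively. So $f$ maps $\sigma S$ to $S$ and $\sigma B$ to $B$. As $f$ is injective on $N$-torsion, it restricts to a $p$-isogeny
\begin{equation}\label{restriction}
f_S:\sigma S\longrightarrow S\quad\text{with}\quad f_S\langle\sigma v\rangle=\langle w\rangle.
\end{equation}
We count the lines $\langle w\rangle\subset V$ which arise in this way.

Let $(\sigma,f,w)$ and $(\sigma',f',w')$ be two such triples with $\sigma|_{k_1}=\sigma'|_{k_1}$. Then $\sigma S=\sigma'S$. The group $\Gal(\ok_0/k_1)$ acts $O$-linearly on $S[N]$, so $\sigma v$ and $\sigma'v$ have the same annihilator $\mathfrak a$ in $\End(\sigma S)[1/p]$. By (\ref{restriction}), the annihilators of $w$ and $w'$ in $O[1/p]$ are $f_S\,\mathfrak a\,f_S^{-1}$ and $f'_S\,\mathfrak a\,(f'_S)^{-1}$. With $\gamma:=f'_Sf_S^{-1}\in O[1/p]^\times$ this gives
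\[
\Ann(w')=\gamma\Ann(w)\gamma^{-1}=\Ann(\gamma w).
\]
A line in $V$ is determined by its annihilator, so $\langle w'\rangle=\gamma\langle w\rangle$.

Since $p^{\Z}$ fixes every line, each restriction $\sigma|_{k_1}$ accounts for at most $|\Gamma|$ lines. But $V$ contains $N+1$ lines, and by (\ref{choiceN}) one of them is left over.
\end{proof}

\subsection{Descent to the prime field}

\begin{proof}[Proof of theorem \ref{main}]
Let $k_0$ be the prime field of $k$, and let $\Omega\supset\ok_0$ be an algebraic closure of $k$. We also write $\mu$ for the composite of base change to $\Omega$ with the homomorphism of theorem \ref{albanese}. Abelian varieties over $\ok_0$ acquire no new homomorphisms over $\Omega$, so lemma \ref{distinct} remains true over $\Omega$.

i) Take $N$ as in subsection \ref{cancellation}, and $v,w$ as in lemma \ref{distinct}. By lemma \ref{products},
\[
x:=[A_v]-[A_w]\in K_0(\Var_{k_2})\quad\text{satisfies}\quad x^2=0.
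\]
Let $t:K_0(\Var_{k_2})\to K_0(\Var_{k_0})$ be the additive map which regards a $k_2$-variety as a $k_0$-variety. It satisfies $t(a)\cdot c=t(a\cdot c_{k_2})$, where $c_{k_2}$ denotes base change. Put $y_N:=t(x)$ and $n:=[k_2:k_0]$. Then
\[
(y_N)_{k_2}=\sum_{\sigma\in\Gal(k_2/k_0)}\sigma x
\]
is a sum of $n$ elements of square zero. Hence
\[
y_N^{\,n+2}=t\big(x\cdot(y_N)_{k_2}^{\,n+1}\big)=0.
\]
We keep the name $y_N$ for the image of this element in $K_0(\Var_k)$. We have
\begin{equation}\label{image}
\mu(y_N)=\sum_{\sigma\in\Gal(k_2/k_0)}\big([\sigma A_v]-[\sigma A_w]\big)\quad\text{in }\Z[\AV_\Omega].
\end{equation}
By lemma \ref{distinct} the coefficient of $[A_w]$ in this sum is negative, so $\mu(y_N)\neq0$.

The elements (\ref{image}) for distinct primes $N$ and $N'$ have disjoint supports. Indeed, as in the proof of (\ref{restriction}), a $p$-isogeny between members of the two supports would map a group of order $N$ injectively to a group of order $N'$. Since $\Z[\AV_\Omega]$ is a free abelian group, the $y_N$ are linearly independent in $K_0(\Var_k)\otimes\Q$.

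ii) Carry out the construction $m$ times. Use varieties $S_1,\ldots,S_m$ with pairwise non-isomorphic quaternion algebras, and elliptic curves $B_1,\ldots,B_m$ defined over $\Q$ which are pairwise non-isogenous over $\oQ$. This gives nilpotent elements $z_1,\ldots,z_m$ with $\mu(z_i)\neq0$.

Let $\Sigma_i\subset\AV_\Omega$ be the support of $\mu(z_i)$. For $i\neq j$ there are no nonzero homomorphisms between members of $\Sigma_i$ and of $\Sigma_j$. So the product map $\Sigma_1\times\cdots\times\Sigma_m\to\AV_\Omega$ is injective, and $\mu(z_1\cdots z_m)\neq0$. Now
\[
m!\,z_1\cdots z_m=\sum_{I\subset\{1,\ldots,m\}}(-1)^{m-|I|}\Big(\sum_{i\in I}z_i\Big)^m.
\]
Hence one of the nilpotent elements $z=\sum_{i\in I}z_i$ satisfies $\mu(z^m)\neq0$.
\end{proof}

\begin{cor}\label{units}
For every field $k$, the group of units of $K_0(\Var_k)$ contains a free abelian group of infinite rank.
\end{cor}

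\begin{proof}
The elements $1+y_N$ are units. The ring $\Z[\AV_\Omega]$ is graded by dimension, and all $\mu(y_N)$ are homogeneous of degree $\dim S+1$. If $\prod_N(1+y_N)^{a_N}=1$, applying $\mu$ and taking the part of this degree gives $\sum_Na_N\mu(y_N)=0$. So all $a_N$ vanish.
\end{proof}

\begin{rem}
We do not know whether theorem \ref{main}, ii) holds over $\overline{\F}_p$. Since $\mu(\Lb)=0$, our proof also does not show that the $y_N$ remain nonzero after inverting $\Lb$.
\end{rem}

\section{Prime ideals}\label{primes}

\begin{theorem}\label{chain}
For every field $k$ there is a strictly increasing sequence
\[
\mathfrak p_1\subsetneq\mathfrak p_2\subsetneq\mathfrak p_3\subsetneq\cdots
\]
of prime ideals of $K_0(\Var_k)$, none of which contains $\Lb$ or a nonzero integer.
\end{theorem}

\begin{cor}
The rings $K_0(\Var_k)$ and $K_0(\Var_k)[\Lb^{-1}]$ are not Noetherian and have infinite Krull dimension. This remains true after tensoring with $\Q$, and after dividing by the nilradical.
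\end{cor}

The proof of the theorem uses the Euler characteristic with values in $\ell$-adic Galois representations, together with Serre's Frobenius tori. These tools were applied to algebraic independence in $K_0(\Var_k)$ by Naumann \cite{Naumann}.

\begin{proof}[Proof of theorem \ref{chain}]
Let $k_0\subset\ok_0\subset\Omega$ be as before and fix a prime $\ell\neq p$. Choose elliptic curves $E_1,E_2,\ldots$ over $\ok_0$ whose endomorphism algebras are pairwise non-isomorphic imaginary quadratic fields $K_i$. In positive characteristic one obtains them by reducing curves with complex multiplication by fields in which $p$ splits \cite{Deuring}. Put $V_i:=H^1(E_{i,\Omega},\oQ_\ell)$.

Let $\Sigma$ be a finite set of $\Omega$-varieties, and choose models of them over a finitely generated subfield $F\subset\Omega$. The absolute Galois group of $F$ acts on $\bigoplus_{X\in\Sigma}H^*_c(X,\oQ_\ell)$. Let $G(\Sigma)$ be the identity component of the Zariski closure of its image. It does not depend on the choices, since any two agree over a larger finitely generated field, and enlarging $F$ replaces the image by a subgroup of finite index.

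If $\Sigma$ contains $E_1,\ldots,E_n$, let $G_n(\Sigma)$ be the identity component of the subgroup of $G(\Sigma)$ acting trivially on $V_1,\ldots,V_n$. For $\Sigma\subset\Sigma'$ the map $G(\Sigma')\to G(\Sigma)$ is surjective, and hence so is $G_n(\Sigma')\to G_n(\Sigma)$. The ring of functions
\[
R_n:=\varinjlim_\Sigma\Oh(G_n(\Sigma))
\]
is a domain, because the groups are connected. The excision sequence and the K\"unneth isomorphism are Galois equivariant for large $F$. So there is a ring homomorphism
\[
\chi_n:K_0(\Var_k)\longrightarrow R_n,\qquad
[X]\longmapsto\Big(g\mapsto\sum_i(-1)^i\tr\big(g\,|\,H^i_c(X_\Omega,\oQ_\ell)\big)\Big).
\]
Let $\mathfrak p_n$ be its kernel, which is a prime ideal. Evaluation at $g=1$ shows that $\mathfrak p_n$ contains neither $\Lb$ nor a nonzero integer. As $G_{n+1}(\Sigma)\subset G_n(\Sigma)$, we have $\mathfrak p_n\subset\mathfrak p_{n+1}$.

It remains to see that this inclusion is strict. Take a model of $E_{n+1}$ over a finite extension of $k_0$, say of degree $e$. Regard it as a $k_0$-variety and let $X$ be its base change to $k$. Then $X_\Omega$ is a disjoint union of $e$ conjugates of $E_{n+1}$. These are isogenous to $E_{n+1}$: in characteristic zero they have the same field of complex multiplication, and in positive characteristic they are Frobenius twists. So for every $j$
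\[
\chi_j([X])(g)=e\cdot\det(1-g\,|\,V_{n+1}).
\]
In particular $[X]\in\mathfrak p_{n+1}$.

Now take $\Sigma=\{E_1,\ldots,E_{n+1}\}$, and let $F$ be a finite extension of $k_0$ over which these curves and their endomorphisms are defined. The Galois action on $V_i$ preserves the two eigenlines of $K_i$, and its determinant does not depend on $i$. So it factors through a torus $T\simeq\mathbb{G}_m^{n+2}$, whose coordinates are the common determinant and one eigenvalue on each $V_i$.

If $F$ is finite, consider its geometric Frobenius. If $F$ is a number field, consider a geometric Frobenius at a place of good reduction whose residue characteristic is different from $\ell$ and splits in $K_1,\ldots,K_{n+1}$. In both cases the curves over the finite field are ordinary. The Frobenius therefore has coordinates $(q,\pi_1,\ldots,\pi_{n+1})$, where $\pi_i\in K_i$, $\pi_i\bar\pi_i=q$, and $\pi_i/\bar\pi_i$ is not a root of unity.

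The elements $q,\pi_1/\bar\pi_1,\ldots,\pi_{n+1}/\bar\pi_{n+1}$ of $\oQ^\times\otimes\Q$ are nonzero eigenvectors of $\Gal(\oQ/\Q)$ for pairwise distinct characters. Hence $q,\pi_1,\ldots,\pi_{n+1}$ are multiplicatively independent, and $G(\Sigma)=T$. It follows that $G_n(\Sigma)$ acts on $V_{n+1}$ through all matrices $\diag(s,s^{-1})$. So $\chi_n([X])$ is the nonzero function $e(2-s-s^{-1})$, and $[X]\notin\mathfrak p_n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Torsion} \emph{Additive torsion in the Grothendieck ring of varieties}, preprint, arXiv:2612.41640.

\bibitem{ASS} T.~Annala, M.~Satriano, E.~Sundbo, \emph{Grothendieck ring of varieties and at-the-characteristic numerical invariants}, preprint, arXiv:2610.02690.

\bibitem{Ber90} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem{Ber93} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993), 5--161.

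\bibitem{Ber99} V.~Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. 137 (1999), 1--84.

\bibitem{Borisov} L.~Borisov, \emph{The class of the affine line is a zero divisor in the Grothendieck ring}, J. Algebraic Geom. 27 (2018), 203--209.

\bibitem{Bourbaki} N.~Bourbaki, \emph{Alg\`ebre commutative}, chapitres 5 et 6, Hermann, 1964.

\bibitem{Deuring} M.~Deuring, \emph{Die Typen der Multiplikatorenringe elliptischer Funktionenk\"orper}, Abh. Math. Sem. Hansischen Univ. 14 (1941), 197--272.

\bibitem{deJong} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem{KS} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem{Lang} S.~Lang, \emph{Abelian varieties}, Interscience, 1959.

\bibitem{LL} M.~Larsen, V.~Lunts, \emph{Motivic measures and stable birational geometry}, Mosc. Math. J. 3 (2003), 85--95.

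\bibitem{LS} Q.~Liu, J.~Sebag, \emph{The Grothendieck ring of varieties and piecewise isomorphisms}, Math. Z. 265 (2010), 321--342.

\bibitem{Naumann} N.~Naumann, \emph{Algebraic independence in the Grothendieck ring of varieties}, Trans. Amer. Math. Soc. 359 (2007), 1653--1683.

\bibitem{Noot} R.~Noot, \emph{Abelian varieties---Galois representation and properties of ordinary reduction}, Compositio Math. 97 (1995), 161--171.

\bibitem{Poonen} B.~Poonen, \emph{The Grothendieck ring of varieties is not a domain}, Math. Res. Lett. 9 (2002), 493--497.

\bibitem{Shimura} G.~Shimura, \emph{On analytic families of polarized abelian varieties and automorphic functions}, Ann. of Math. 78 (1963), 149--192.

\bibitem{Shioda} T.~Shioda, \emph{Supersingular K3 surfaces}, in: Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. 732, Springer, 1979, 564--591.

\bibitem{Swan} R.~Swan, \emph{Projective modules over group rings and maximal orders}, Ann. of Math. 76 (1962), 55--61.

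\bibitem{Thuillier} A.~Thuillier, \emph{G\'eom\'etrie toro\"{\i}dale et g\'eom\'etrie analytique non archim\'edienne}, Manuscripta Math. 123 (2007), 381--451.

\end{thebibliography}

\end{document}
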